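\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\E{{\sf E}}
\def\Pr{{\sf P}}
\def\RR{\mathcal{R}}
\def\EE{\mathcal{E}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\supp{\mathrm{supp}}
\def\dist{\mathrm{dist}}
\def\Cu{C^*_{u}}
\def\Cql{C^*_{ql}}

\title{Quasi-local operators and fractional partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Roe asked whether every quasi-local operator on a metric space is a norm limit
of operators with finite propagation. For spaces of bounded geometry, the
answer is known to be positive under property A, and negative in the presence
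of expanders. We show that property A is the exact dividing line. If it fails,
then the quasi-local algebra does not even embed in any uniform Roe algebra.
The proof uses tools of combinatorial optimization: fractional partitions,
duality, a greedy algorithm, and a rounding theorem whose loss does not depend
on the dimension.
\end{abstract}

\section{Introduction}

\subsection{Narrow bands and small blocks}

There are two reasonable ways to say that a matrix indexed by the points of a
metric space lives near its diagonal. We may ask that it can be approximated in
operator norm by matrices vanishing outside a band. Or we may ask only that
every block whose rows are far from its columns has small norm. The first
condition implies the second. The second is much easier to check, but to get
back from it one would have to assemble many small blocks into one small
matrix.

The problem of comparing the two conditions goes back to Roe \cite{Roe}. Our
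aim is to determine the spaces on which they agree. In one step we apply a technique that
Lov\'asz \cite{Lov} used for hyperfinite graphings: relax a partition problem
to a linear program, and read off the obstruction from the dual.

\subsection{The two algebras}

All metric spaces $(X,d)$ in this paper have {\it bounded geometry}: the
maximum size $\nu_X(R)$ of a closed ball $B(x,R)$ is finite for every $R$. For
$A\subseteq X$, we denote by $\one_A$ the orthogonal projection of $\ell^2(X)$
onto $\ell^2(A)$.

A bounded operator $K$ on $\ell^2(X)$ has {\it propagation at most $R$}, if
$K_{xy}=0$ whenever $d(x,y)>R$. The norm closure of the set of operators with
finite propagation is the {\it uniform Roe algebra} $\Cu(X)$. A bounded
operator $T$ is {\it quasi-local}, if
\[
\sup\bigl\{\|\one_AT\one_B\|:~d(A,B)>R\bigr\}\to0\qquad(R\to\infty).
\]
These operators form a $C^*$-algebra $\Cql(X)$, which contains $\Cu(X)$.

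\subsection{Property A}

We say that $X$ satisfies $A(r,\eps)$, if there is a number $S$ and there are
probability measures $\mu_x$ supported on $B(x,S)$ $(x\in X)$ such that
$\|\mu_x-\mu_y\|_1\le\eps$ whenever $d(x,y)\le r$. The space has {\it property
A}, if it satisfies $A(r,\eps)$ for all $r,\eps>0$. (This is the form that
Higson and Roe \cite{HR} gave to Yu's definition.)

The equality of the two algebras was proved by \v{S}pakula and Tikuisis
\cite{ST} for spaces with straight finite decomposition complexity.
\v{S}pakula and Zhang \cite{SZ} extended this as follows.

\begin{prop}\label{PROP:SZ}
If $X$ has property A, then $\Cql(X)=\Cu(X)$.
\end{prop}

The first spaces on which the algebras differ were found by Ozawa \cite{Oz}.
Answering a question from \cite{BBFVW}, he showed that the product
$\prod_kM_k$ of matrix algebras embeds in no uniform Roe algebra, but it does
embed in $\Cql(X)$ if $X$ contains a sequence of expanders. There are, however,
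spaces without property A that embed coarsely in Hilbert space, and so contain
no expanders \cite{AGS,Osa}. To our knowledge, the converse of Proposition
\ref{PROP:SZ} has remained open. It is our main result.

\begin{theorem}\label{THM:MAIN}
For a metric space $X$ of bounded geometry, the following are equivalent:

{\rm(a)} $X$ has property A;

{\rm(b)} $\Cql(X)=\Cu(X)$;

{\rm(c)} $\Cql(X)$ is $*$-isomorphic to a subalgebra of $\Cu(Z)$ for some space
$Z$ of bounded geometry.
\end{theorem}

Here (a)$\Rightarrow$(b) is Proposition \ref{PROP:SZ}, and (b)$\Rightarrow$(c)
is trivial. We prove (c)$\Rightarrow$(a) in a quantitative form. The case when
$Z=X$ and $\Phi$ is the inclusion map is the one to keep in mind.

\begin{theorem}\label{THM:QUANT}
Suppose that $X$ does not have property A, and let $0<\alpha<1$. Let $Z$ be a
space of bounded geometry, and let $\Phi$ be an injective $*$-homomorphism from
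$\Cql(X)$ to the bounded operators on $\ell^2(Z)$. Then there is an operator
$T$ on $\ell^2(X)$ with $\|T\|\le7$ and
\begin{equation}\label{EQ:DECAY}
\|\one_AT\one_B\|\le C\exp\bigl(-d(A,B)^\alpha\bigr)\qquad(A,B\subseteq X)
\end{equation}
for some constant $C$, such that $\Phi(T)$ is at distance at least $1$ from
$\Cu(Z)$.
\end{theorem}

A finitely generated group has property A if and only if it is exact
\cite{OzEx}. Together with the examples quoted above, this gives two
consequences.

\begin{corollary}
A finitely generated group $\Gamma$ is exact if and only if
$\Cql(\Gamma)=\Cu(\Gamma)$. There are spaces of bounded geometry, and even
finitely generated groups, that embed coarsely in Hilbert space and carry
quasi-local operators outside the uniform Roe algebra.
\end{corollary}

\subsection{Where rounding comes in}

Let us see how far a straightforward attempt takes us. If property A fails,
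then there are finite sets $Y\subseteq X$ carrying symmetric matrices $P$ that
are uniformly close to band matrices, have eigenvalue $1$, and have arbitrarily
short columns. This is essentially a theorem of Roe and Willett \cite{RW}; we
derive the version we need by linear programming in Section \ref{SEC:FRAC}. For
an expander, $P$ can be the projection onto the constants.

Imitating Ozawa's construction, we take diagonal $\pm1$ matrices
$U_1,\dots,U_k$ and an orthogonal $k\times k$ matrix $a$, and form
\begin{equation}\label{EQ:TA}
T_a=\sum_{i,j=1}^k a_{ij}U_iP^2U_j.
\end{equation}
If $k$ is large, then for a suitable $a$ this matrix is far from all narrow
band matrices, whatever the signs are (Section \ref{SEC:DUAL}). So we need
signs for which $T_a$ is bounded and quasi-local, with bounds {\it independent
of $k$}.

This problem has an obvious fractional solution: use the uniform distribution
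on all sign patterns at every point. But we need a single choice of signs that
works for all vectors at once. Independent random signs will not do, since we
have no bound on $|Y|$ in terms of the column lengths, and so long unlucky
patterns may occur somewhere. The main step is to round the fractional solution
nevertheless.

\section{Rounding on a finite graph}\label{SEC:ROUND}

\subsection{Signings}

In this section we fix an integer $D\ge2$, a function
$\varphi:~[-1,1]\to[-1,1]$, and real polynomials $\varphi_n$ of degree at most
$n$ such that
\[
\omega_n=\max_{[-1,1]}|\varphi-\varphi_n|=O(1/n).
\]
Let $G$ be a finite graph on node set $Y$, with all degrees at most $D$. We
write $\dist$ for its graph distance. Note that at most $D^{n+1}$ nodes are
within distance $n$ of any given node.

A {\it local matrix} on $G$ is a real symmetric $Y\times Y$ matrix $M$ such
that $\|M\|\le1$, and $M_{xy}=0$ for distinct nonadjacent nodes $x,y$. We put
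$P=\varphi(M)$ and $P_n=\varphi_n(M)$. Then
\[
\|P\|\le1,\qquad \|P-P_n\|\le\omega_n,\qquad
(P_n)_{xy}=0\quad\text{if }\dist(x,y)>n.
\]
These matrices act coordinatewise on functions $v:~Y\to\R^k$. We write
$|\cdot|$ for the euclidean norm in $\R^k$, and $\|v\|^2=\sum_x|v(x)|^2$.

For $s\in\{-1,1\}^k$ and $y\in\R^k$, define
\[
g(s,y)=\frac{\langle s,y\rangle^2}{|y|},\qquad g(s,0)=0.
\]
Clearly $0\le g(s,y)\le k|y|$. For $y\ne0$, the gradient in $y$ has length at
most $3k$, and hence $g(s,\cdot)$ is $3k$-Lipschitz. If $s$ is chosen uniformly
at random, then $\E\langle s,y\rangle^4\le3|y|^4$, and so
\begin{equation}\label{EQ:FOURTH}
\E\,g(s,y)^2\le3|y|^2.
\end{equation}
A {\it signing} is a map $u:~Y\to\{-1,1\}^k$. For a signing $u$ and a function
$w:~Y\to\R^k$, let
\[
F(w)=\Bigl(\sum_{x\in Y}g\bigl(u(x),w(x)\bigr)^2\Bigr)^{1/2}.
\]
By \eqref{EQ:FOURTH}, the average of $F(w)^2$ over all signings is at most
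$3\|w\|^2$. The next theorem says that on the range of $P$, one signing does
almost as well.

\begin{theorem}\label{THM:ROUND}
For every $k\ge1$ there is an $\eta_k>0$, independent of $G$ and $M$, with the
following property. If every column of $P$ has squared length at most $\eta_k$,
then there is a signing for which
\[
F(Pv)\le7\|v\|\qquad\text{for all }v:~Y\to\R^k.
\]
\end{theorem}

\begin{proof}
We start with the parameters. Choose $n\ge1$ with $\omega_n\le1/(3k)$, and let
\[
\tau=2kD^{n+1},\qquad \Lambda=(2D)^{18k^2n}.
\]
For $0<p<1$, define
\begin{align*}
&n'=\lceil p^{-2/3}\rceil,\qquad \Delta=D^{2n'+1},\qquad Q=2k\Delta^2,\\
&\beta=\tau^2\bigl(1+2\ln(2Q)\bigr),\qquad
\gamma=k\sqrt{3/p}\,(p+\omega_{n'}).
\end{align*}
As $p\to0$, we have $\beta p=O(p^{1/3})$ and $\gamma=O(p^{1/6})$. So we can fix
$p$ such that
\begin{equation}\label{EQ:P}
(3k+3)\gamma+\sqrt{3\beta p}\le\frac1{2\Lambda}.
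\end{equation}
We set $\eta_k=p^2$.

Let $\widetilde F$ be defined like $F$, with $\min(g,\tau)$ in place of $g$.
Both $F$ and $\widetilde F$ are $3k$-Lipschitz with respect to $\|\cdot\|$.
Their squares are additive on functions with disjoint supports, and
$F(tw)=tF(w)$ for $t\ge0$.

We treat three classes of functions, in increasing order of generality. Let
$\mathbf e_1,\dots,\mathbf e_k$ be the standard basis of $\R^k$. We call
$z:~Y\to\R^k$ {\it discrete}, if each of its values is $0$ or
$\pm(k/p)\mathbf e_i$ for some $i$.

\begin{claim}\label{CLAIM:DISCRETE}
There is a signing such that every discrete function $z$ satisfies
\begin{equation}\label{EQ:DISCRETE}
\widetilde F(P_{n'}z)^2\le6\|P_{n'}z\|^2+\beta\,|\supp(z)|.
\end{equation}
\end{claim}

Join two nodes if their distance in $G$ is at most $2n'$. This gives an
auxiliary graph with degrees at most $\Delta$. If we split $z$ along the
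components that $\supp(z)$ induces in this graph, then the images of the parts
under $P_{n'}$ have disjoint supports. So both sides of \eqref{EQ:DISCRETE} are
additive, and it suffices to consider those $z\ne0$ whose support is connected
in the auxiliary graph.

Choose the vectors $u(x)$ independently and uniformly. Let $E_z$ be the event
that \eqref{EQ:DISCRETE} fails for $z$, and let $j=|\supp(z)|$ be its {\it
size}. The quantity $\widetilde F(P_{n'}z)^2/\tau^2$ is a sum of independent
random variables $\xi_x\in[0,1]$, and by \eqref{EQ:FOURTH} its expectation is
at most $3\|P_{n'}z\|^2/\tau^2$. Since $\E e^{\xi_x}\le e^{2\E\xi_x}$, Markov's
inequality gives
\begin{equation}\label{EQ:PROB}
\Pr(E_z)\le e^{-\beta j/\tau^2}=e^{-j}(2Q)^{-2j}.
\end{equation}

The event $E_z$ is determined by the vectors $u(x)$ with
$\dist(x,\supp(z))\le n'$. We say that it {\it involves} these nodes; there are
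at most $j\Delta\le jQ$ of them. A connected set of $j$ nodes can be traversed
by a walk of $2j-2$ steps starting at any of its nodes. Hence a given node is
involved in at most $\Delta\cdot\Delta^{2j-2}(2k)^j\le Q^j$ events of size $j$.

Give weight $t_z=(2Q)^{-2j}$ to an event of size $j$. The total weight of the
events involving a given node is at most $\sum_{j\ge1}(4Q)^{-j}\le1/(2Q)$.
Write $z'\sim z$ if $z'\ne z$ and the two events involve a common node. Then
$\sum_{z'\sim z}t_{z'}\le j/2$. Using $1-t\ge e^{-2t}$ for $0\le t\le1/2$, we
get from \eqref{EQ:PROB} that
\[
\Pr(E_z)\le t_ze^{-j}\le t_z\prod_{z'\sim z}(1-t_{z'}).
\]
This is the hypothesis of the general Local Lemma \cite[Lemma 5.1.1]{AS}. So
with positive probability none of the events occurs, which proves the claim. We
fix such a signing.

\begin{claim}\label{CLAIM:FLAT}
If $|v(x)|\le1$ for all $x$, and $m=|\supp(v)|$, then
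\[
F(P_nv)\le4\|v\|+\frac{\sqrt m}{2\Lambda}.
\]
\end{claim}

The entries of $P_n$ are at most $2$ in absolute value, so
$|(P_nv)(x)|\le2D^{n+1}=\tau/k$. Hence the truncation has no effect on $P_nv$,
and
\begin{equation}\label{EQ:TRUNC}
F(P_nv)=\widetilde F(P_nv)\le\widetilde F(Pv)+3k\omega_n\|v\|
\le\widetilde F(Pv)+\|v\|.
\end{equation}

Next we round $v$ to a random discrete function $z$. Independently for each
node $x$, let $z(x)=(k/p)\,\mathrm{sgn}(v_i(x))\,\mathbf e_i$ with probability
$p|v_i(x)|/k$ $(i=1,\dots,k)$, and let $z(x)=0$ otherwise. Then
$\E z(x)=v(x)$, $\Pr(z(x)\ne0)\le p$ and $\E|z(x)|^2\le k^2/p$. By
independence,
\[
\E\|P(z-v)\|^2=\sum_{x\in\supp(v)}\|P\delta_x\|^2\,\E|z(x)-v(x)|^2
\le\eta_k\frac{k^2m}{p}.
\]
(This is the only place where we use that the columns of $P$ are short.) Also,
$\E|\supp(z)|\le pm$. By Markov's inequality, there is an outcome with
\[
\|P(z-v)\|\le pk\sqrt{3m/p}\qquad\text{and}\qquad|\supp(z)|\le3pm.
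\]
The second inequality implies that $\|z\|\le k\sqrt{3m/p}$, and therefore
\[
\|Pv-P_{n'}z\|\le\|P(v-z)\|+\omega_{n'}\|z\|\le\gamma\sqrt m.
\]
In particular, $\|P_{n'}z\|\le\|v\|+\gamma\sqrt m$. By Claim
\ref{CLAIM:DISCRETE} and \eqref{EQ:P},
\begin{align*}
\widetilde F(Pv)&\le\widetilde F(P_{n'}z)+3k\gamma\sqrt m
\le3\|P_{n'}z\|+\sqrt{3\beta pm}+3k\gamma\sqrt m\\
&\le3\|v\|+\frac{\sqrt m}{2\Lambda}.
\end{align*}
Together with \eqref{EQ:TRUNC}, this proves the claim.

\medskip

Finally, let $v$ be arbitrary. We cut it into pieces to which Claim
\ref{CLAIM:FLAT} applies after scaling. Define
\[
h(x)=\max_{y\in Y}\,(2D)^{-\dist(x,y)}|v(y)|.
\]
Then $h\ge|v|$, the values of $h$ at adjacent nodes differ by a factor of at
most $2D$, and
\begin{equation}\label{EQ:H}
\sum_xh(x)^2\le\|v\|^2\sum_{i\ge0}D^i(2D)^{-2i}\le2\|v\|^2.
\end{equation}
If $h(x)>0$, we call $\lfloor\log_{2D}h(x)\rfloor$ the {\it level} of $x$. The
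levels of adjacent nodes differ by at most $1$.

Divide the integers into consecutive intervals of $2n$ elements, and color
these intervals periodically with $9k^2$ colors. For one of the colors, the
nodes whose level has this color contribute at most $\|v\|^2/(9k^2)$ to
$\|v\|^2$. Changing $v$ to $0$ on these nodes, we get a function $v^\circ$ with
$\|v-v^\circ\|\le\|v\|/(3k)$. Thus
\begin{equation}\label{EQ:VO}
\|Pv-P_nv^\circ\|\le\|v-v^\circ\|+\omega_n\|v^\circ\|\le\frac{2\|v\|}{3k}.
\end{equation}

The remaining levels form runs of fewer than $18k^2n$ consecutive integers.
Write $v^\circ=\sum_jv^j$, where each $v^j\ne0$ is the restriction of $v^\circ$
to one run. The supports of different $v^j$ are more than $2n$ apart, so the
functions $P_nv^j$ have disjoint supports. Let $m_j=|\supp(v^j)|$, and let
$h_j$ be the maximum of $h$ on $\supp(v^j)$. On this support we have
$|v^j|\le h_j$ and $h\ge h_j/\Lambda$. So \eqref{EQ:H} gives
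\[
\sum_jh_j^2m_j\le2\Lambda^2\|v\|^2.
\]
We apply Claim \ref{CLAIM:FLAT} to each $v^j/h_j$, and then use Minkowski's
inequality:
\[
F(P_nv^\circ)=\Bigl(\sum_jF(P_nv^j)^2\Bigr)^{1/2}
\le4\|v\|+\frac1{2\Lambda}\Bigl(\sum_jh_j^2m_j\Bigr)^{1/2}\le5\|v\|.
\]
By \eqref{EQ:VO} and the Lipschitz property of $F$, we conclude that
$F(Pv)\le7\|v\|$.
\end{proof}

\begin{remark}
The three devices in this proof are borrowed. Applying the Local Lemma to
connected sets, in order to get a norm bound independent of the number of
nodes, is an idea of Bilu and Linial \cite{BL}. The random sparsification in
Claim \ref{CLAIM:FLAT} is Maurey's empirical method \cite{Pis}. Cutting along
periodically chosen orders of magnitude was used by Elek \cite{Elek} in a
related context.
\end{remark}

\subsection{From signings to operators}

Given a signing $u$, let $U_i$ be the diagonal matrix with entries $u_i(x)$,
and define $T_a$ by \eqref{EQ:TA}. This is a real matrix, so its norm, and the
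norms of its blocks, are the same over the real and the complex field.

\begin{corollary}\label{COR:QL}
Let $u$ be a signing as in Theorem \ref{THM:ROUND}, and let $a$ be any
orthogonal $k\times k$ matrix. Then $\|T_a\|\le7$, and for all $n\ge1$ and
$A,B\subseteq Y$ with $\dist(A,B)>2n$,
\[
\|\one_AT_a\one_B\|\le14\sqrt{\omega_n}.
\]
\end{corollary}

\begin{proof}
Define $W:~\ell^2(Y,\R^k)\to\ell^2(Y,\R)$ by
$(Wv)(x)=\langle u(x),(Pv)(x)\rangle$. Then $T_a=WaW^*$, where $a$ acts on the
value at each node. By the Cauchy--Schwarz inequality,
\[
\|\one_AWv\|^2=\sum_{x\in A}|(Pv)(x)|\,g\bigl(u(x),(Pv)(x)\bigr)
\le\|\one_APv\|\,F(Pv)\le7\|\one_APv\|\,\|v\|.
\]
Hence for any two sets $A,C\subseteq Y$,
\begin{equation}\label{EQ:W}
\|\one_AW\one_C\|^2\le7\|\one_AP\one_C\|.
\end{equation}
In particular, $\|W\|^2\le7$, and so $\|T_a\|\le7$.

Let $C$ consist of the nodes within distance $n$ of $A$. Then
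$\one_AP_n\one_{Y\setminus C}=0$ and $\one_BP_n\one_C=0$, so the corresponding
blocks of $P$ have norm at most $\omega_n$. Since $a$ commutes with $\one_C$,
we get by \eqref{EQ:W} that
\[
\|\one_AT_a\one_B\|\le\|\one_AW\one_{Y\setminus C}\|\,\|W\|
+\|W\|\,\|\one_BW\one_C\|\le14\sqrt{\omega_n}.\qedhere
\]
\end{proof}

\section{Fractional partitions in metric spaces}\label{SEC:FRAC}

\subsection{The linear program and its dual}

Throughout this section, $X$ is a space that fails $A(r,\eps)$, where
$0<\eps\le1$. Let $G$ be the graph on $X$ in which distinct points are adjacent
if their distance is at most $r$, and let $D\ge2$ be a bound on its degrees.

For a finite set $V\subseteq X$, let $\RR_S(V)$ be the family of its nonempty
subsets with diameter at most $S$ in $X$. For $A\subseteq V$, let
$\partial_VA$ be the set of edges between $A$ and $V\setminus A$. As in
\cite{Lov}, a {\it fractional $\RR_S(V)$-partition} is a weighting
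$\lambda:~\RR_S(V)\to\R_+$ such that $\sum_{A\ni x}\lambda_A=1$ for every
$x\in V$. The {\it load} of an edge $e$ of $G[V]$ is the sum of $\lambda_A$
over all sets $A$ with $e\in\partial_VA$.

\begin{lemma}\label{LEM:PRIMAL}
For every $S>0$ and every finite set $V_0\subseteq X$, there is a finite set
$V\subseteq X\setminus V_0$ such that every fractional $\RR_S(V)$-partition has
an edge with load larger than $\eps$.
\end{lemma}

\begin{proof}
Suppose not. For a finite set $V\subseteq X\setminus V_0$, take a fractional
partition $\lambda$ with all loads at most $\eps$. Choose a point $q_A$ in each
set $A\in\RR_S(V)$, and let $\mu_x=\sum_{A\ni x}\lambda_A\delta_{q_A}$. This is
a probability measure on the finite set $B(x,S)$. If $xy$ is an edge, then
$\|\mu_x-\mu_y\|_1$ is at most its load. By compactness, there are measures
with these properties for all $x\in X\setminus V_0$ simultaneously.

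If $V_0=\emptyset$, this is already a contradiction. Otherwise, let $\pi$ be
the map that collapses the finite set $\{x:~d(x,V_0)\le S+r\}$ to one of its
points $x_0$, and fixes all other points. Push every $\mu_x$ forward along
$\pi$. This does not increase $\ell^1$ distances, and the supports stay within
a bounded distance of the corresponding points. Every point adjacent to $V_0$
now has the measure $\delta_{x_0}$, and we assign $\delta_{x_0}$ to the points
of $V_0$ as well. So $X$ satisfies $A(r,\eps)$, a contradiction.
\end{proof}

Minimizing the largest load is a linear program. By duality, for the set $V$ in
the lemma there is a probability distribution $c$ on the edges of $G[V]$ such
that
\begin{equation}\label{EQ:DUAL}
\sum_A\lambda_A\,c(\partial_VA)>\eps
\end{equation}
for every fractional $\RR_S(V)$-partition $\lambda$. Let $m(x)$ be the total
$c$-weight of the edges at $x$, so that $m(V)=2$. A greedy algorithm turns
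\eqref{EQ:DUAL} into an inequality for each individual small set.

\begin{lemma}\label{LEM:GREEDY}
There is a nonempty set $Y\subseteq V$ such that
$c(\partial_YA)>\frac\eps4m(A)$ for every $A\in\RR_S(Y)$.
\end{lemma}

\begin{proof}
Start with $Y=V$, and as long as some $A\in\RR_S(Y)$ violates the inequality,
delete $A$ from $Y$. Suppose that we end with the empty set. Then the deleted
sets form a partition of $V$. An edge between two of its classes lies in
$\partial_YA$ at the moment when the first of these classes is deleted. So such
edges have total weight at most $\frac\eps4m(V)=\eps/2$. The left side of
\eqref{EQ:DUAL} is then at most $\eps$ for this partition, which is impossible.
\end{proof}

\subsection{Matrices with short columns}

Let $\kappa=1-\eps^2/64$.

\begin{prop}\label{PROP:SHORT}
Let $\varphi:~[-1,1]\to[-1,1]$ vanish on $[-1,\sqrt\kappa\,]$, and let
$\varphi(1)=1$. For every $\eta>0$ and every finite set $V_0\subseteq X$, there
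is a finite set $Y\subseteq X\setminus V_0$ and a local matrix $M$ on $G[Y]$
such that $P=\varphi(M)$ has eigenvalue $1$, and every column of $P$ has
squared length at most $\eta$.
\end{prop}

\begin{proof}
Choose an integer $t\ge1$ with $\kappa^t\le\eta$, and apply Lemmas
\ref{LEM:PRIMAL} and \ref{LEM:GREEDY} with $S=2tr$. Considering singletons, we
see that $m>0$ on $Y$. For $f:~Y\to\R$, let
\[
\EE(f)=\sum_{xy}c_{xy}\bigl(f(x)-f(y)\bigr)^2,\qquad
\|f\|_m^2=\sum_{x\in Y}m(x)f(x)^2,
\]
where the first sum is over the edges of $G[Y]$. Then
$0\le\EE(f)\le2\|f\|_m^2$.

If $\supp(f)$ has diameter at most $S$, then we can apply Lemma
\ref{LEM:GREEDY} to the level sets of $f^2$. Integrating, and using the
Cauchy--Schwarz inequality, we get
\[
\frac\eps4\|f\|_m^2\le\sum_{xy}c_{xy}\bigl|f(x)^2-f(y)^2\bigr|
\le\sqrt{2\EE(f)}\,\|f\|_m.
\]
So $\EE(f)\ge\frac{\eps^2}{32}\|f\|_m^2$ for such functions.

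Define the symmetric matrix $M$ by
$\langle f,Mf\rangle=\|f\|^2-\frac12\EE(f/\sqrt m)$. This is a positive
semidefinite local matrix. It fixes the vector $\sqrt m$, and hence so does
$P$. Furthermore, $\|\one_BM\one_B\|\le\kappa$ for every $B\in\RR_S(Y)$. Taking
$B=Y\cap B(x,tr)$, we obtain
\[
\|M^t\delta_x\|=\|(\one_BM\one_B)^t\delta_x\|\le\kappa^t.
\]
Since $|\varphi(s)|\le(s/\sqrt\kappa)^t$ for $0\le s\le1$, it follows that
$\|P\delta_x\|^2\le\kappa^{-t}\|M^t\delta_x\|^2\le\kappa^t\le\eta$.
\end{proof}

We shall use a function $\varphi$ that is very close to polynomials. The
construction is classical \cite{Ing}.

\begin{lemma}\label{LEM:PHI}
For every $0<\sigma<1$ there is a function $\varphi$ as in Proposition
\ref{PROP:SHORT}, together with polynomials $\varphi_n$ of degree at most $n$,
such that $\omega_n=O(\exp(-bn^\sigma))$ for some $b>0$.
\end{lemma}

\begin{proof}
Let $\theta=\arccos\sqrt\kappa$, and let $l_j=l_1j^{-1/\sigma}$, where $l_1>0$
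is so small that $2\sum_jl_j<\theta$. Take two independent uniform random
variables on each of the intervals $[-l_j,l_j]$, and let $\psi$ be the density
of their total sum. Its Fourier transform is
\[
\widehat\psi(t)=\prod_{j\ge1}\Bigl(\frac{\sin l_jt}{l_jt}\Bigr)^2.
\]
At least $\lfloor(l_1|t|/2)^\sigma\rfloor$ of the factors are at most $1/4$, so
$0\le\widehat\psi(t)=O(\exp(-b'|t|^\sigma))$ for some $b'>0$. Thus $\psi$ is
continuous and even, it is largest at $0$, and it vanishes outside
$(-\theta,\theta)$. Define $\varphi(\cos t)=\psi(t)/\psi(0)$ for $|t|\le\pi$.
The partial sums of the cosine series of this function are the required
polynomials in $\cos t$.
\end{proof}

\section{Distance from the uniform Roe algebra}\label{SEC:DUAL}

\subsection{A dual certificate}

To bound the distance of $T_a$ from band matrices, we exhibit a linear
functional that is large on $T_a$ and small on all of them. The following lemma
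plays the role that the non-embedding theorem for $\prod_kM_k$ has in
\cite{Oz}. That theorem does not apply directly, since $P$ need not be a
projection.

\begin{lemma}\label{LEM:CERT}
Let $P$ be a real symmetric $Y\times Y$ matrix with eigenvalue $1$, and let
$u:~Y\to\{-1,1\}^k$ be any signing. Let $J:~\ell^2(Y)\to\ell^2(Z)$ be a linear
isometry, and let $R>0$. Then there is an orthogonal $k\times k$ matrix $a$
such that
\[
\|T_a-J^*KJ\|\ge1-\frac{8\nu_Z(R)}{\sqrt k}
\]
for every operator $K$ on $\ell^2(Z)$ with propagation at most $R$ and norm at
most $8$.
\end{lemma}

\begin{proof}
Let $w$ be a real unit vector with $Pw=w$, and let $\xi_i=U_iw$. For an
orthogonal matrix $a$, define a linear functional on $Y\times Y$ matrices by
\[
L_a(H)=\frac1k\sum_{i,j}a_{ij}\langle\xi_i,H\xi_j\rangle.
\]
(Inner products are linear in the second variable.) Since
$\sum_i\|\sum_ja_{ij}\xi_j\|^2=\sum_j\|\xi_j\|^2=k$, the Cauchy--Schwarz
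inequality gives $|L_a(H)|\le\|H\|$.

Let $a$ be a uniformly chosen signed permutation matrix. Then
$\E(a_{ij}a_{i'j'})$ equals $1/k$ if $(i,j)=(i',j')$, and $0$ otherwise. The
number $L_a(T_a)$ is real, and since $PU_i\xi_i=w$, we have
\begin{equation}\label{EQ:LARGE}
\E L_a(T_a)=\frac1{k^2}\sum_{i,j}\langle PU_i\xi_i,PU_j\xi_j\rangle=1.
\end{equation}

Let $\zeta_i=J\xi_i$, and write $\zeta(x)=(\zeta_1(x),\dots,\zeta_k(x))$ for
$x\in Z$. Then $\sum_x|\zeta(x)|^2=k$. If $K$ is as in the lemma, then its
entries are at most $8$ in absolute value, and so $|L_a(J^*KJ)|\le8I(a)$, where
\[
I(a)=\frac1k\sum_{d(x,y)\le R}
\Bigl|\sum_{i,j}a_{ij}\overline{\zeta_i(x)}\zeta_j(y)\Bigr|.
\]
Note that $I(a)$ does not depend on $K$. The inner sum has second moment
$|\zeta(x)|^2|\zeta(y)|^2/k$, and hence
\begin{equation}\label{EQ:SMALL}
\E I(a)\le k^{-3/2}\sum_{d(x,y)\le R}|\zeta(x)|\,|\zeta(y)|
\le\frac{\nu_Z(R)}{\sqrt k}.
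\end{equation}
By \eqref{EQ:LARGE} and \eqref{EQ:SMALL}, some choice of $a$ satisfies
$L_a(T_a)-8I(a)\ge1-8\nu_Z(R)/\sqrt k$. This $a$ has the required property.
\end{proof}

\subsection{Proof of Theorem \ref{THM:QUANT}}

Choose $r$ and $\eps\le1$ such that $X$ fails $A(r,\eps)$, and define $G$, $D$
and $\kappa$ as in Section \ref{SEC:FRAC}. Fix $\sigma$ with
$\alpha<\sigma<1$, and take $\varphi$ from Lemma \ref{LEM:PHI}. These data
determine the numbers $\eta_k$ of Theorem \ref{THM:ROUND}.

Applying Proposition \ref{PROP:SHORT} repeatedly, we get disjoint finite sets
$Y_1,Y_2,\ldots\subseteq X$ with local matrices $M^{(k)}$ on $G[Y_k]$, such
that $\varphi(M^{(k)})$ has eigenvalue $1$ and columns of squared length at
most $\eta_k$. On each $Y_k$ we fix a signing with values in $\{-1,1\}^k$, as
given by Theorem \ref{THM:ROUND}.

The algebra $\Cql(X)$ contains the full matrix algebra on $\ell^2(Y_k)$, and
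$\Phi$ restricts to a nonzero representation of this matrix algebra. So there
is an isometry $J_k:~\ell^2(Y_k)\to\ell^2(Z)$ with $\Phi(H)J_k=J_kH$ for every
$Y_k\times Y_k$ matrix $H$. In particular $\Phi(\one_{Y_k})J_k=J_k$, which
implies that
\begin{equation}\label{EQ:COMPRESS}
J_k^*\Phi(H)J_k=\one_{Y_k}H\one_{Y_k}\qquad\text{for all }H\in\Cql(X).
\end{equation}

Let $R_k\to\infty$ so slowly that $\nu_Z(R_k)/\sqrt k\to0$. Apply Lemma
\ref{LEM:CERT} on $Y_k$ with $J_k$ and $R_k$, and call the resulting matrix
$T^{(k)}$. Let $T$ be the direct sum of the matrices $T^{(k)}$, extended by $0$
to the rest of $X$.

By Corollary \ref{COR:QL}, we have $\|T\|\le7$. If $d(A,B)>2nr$, then
$A\cap Y_k$ and $B\cap Y_k$ are more than $2n$ apart in $G[Y_k]$. So the same
corollary gives
\[
\|\one_AT\one_B\|=\sup_k\|\one_AT^{(k)}\one_B\|\le14\sqrt{\omega_n}.
\]
Since $\sigma>\alpha$, this implies \eqref{EQ:DECAY}. In particular,
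$T\in\Cql(X)$.

Suppose that $\|\Phi(T)-K\|<1$ for some operator $K$ with finite propagation.
Then $\|K\|\le8$, and the propagation of $K$ is at most $R_k$ for all large
$k$. For these $k$, we get by \eqref{EQ:COMPRESS} and Lemma \ref{LEM:CERT} that
\[
\|\Phi(T)-K\|\ge\|T^{(k)}-J_k^*KJ_k\|\ge1-\frac{8\nu_Z(R_k)}{\sqrt k}.
\]
The right side tends to $1$, a contradiction. This completes the proof of
Theorem \ref{THM:QUANT}, and with it the proof of Theorem \ref{THM:MAIN}.
\hfill$\square$

\section{Concluding questions and remarks}

{\bf 1.} The decay in \eqref{EQ:DECAY} cannot be improved much. Let $X$ be a
connected graph with degrees at most $D$, and suppose that
$\|\one_AT\one_B\|\le C\rho^{d(A,B)}$ with some $\rho<1/D$. Then the absolute
row and column sums of $T$ outside a band of width $R$ tend to $0$ uniformly,
and so $T\in\Cu(X)$. Does every space without property A carry an operator
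outside $\Cu(X)$ whose blocks decay at {\it some} exponential rate? Our method
does not give this, since $\varphi$ vanishes on an interval and so cannot be
analytic.

\medskip

\noindent{\bf 2.} The same example works for the non-uniform Roe algebra, which
is the closure of the locally compact operators with finite propagation on
$\ell^2(X)\otimes\ell^2(\mathbb N)$. Take $\Phi$ to be the inclusion in Theorem
\ref{THM:QUANT}, and tensor $T$ with a projection of rank one. The result is
locally compact and quasi-local. Compressing by the same projection shows that
it is at distance at least $1$ from every operator with finite propagation.

\medskip

\noindent{\bf 3.} Proposition \ref{PROP:SZ} is proved in \cite{SZ} for
operators on $\ell^p(X)$ with $1<p<\infty$. Is the converse true for $p\ne2$?
We have used the spectral theorem both to define $P$ and to approximate it by
band matrices.

\medskip

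\noindent{\bf 4.} Our operator is assembled from finite blocks, with signs
chosen by the Local Lemma. If $\Gamma$ is a non-exact group, is there a
quasi-local operator outside $\Cu(\Gamma)$ that commutes with the translations
preserving the metric?

\end{document}
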